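\documentclass[a4paper,10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\bI{\mathbf I}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\sign{sign}
\DeclareMathOperator\ad{ad}

\title{Lagrangian intersections over the integers \\ and the Casson invariant as a signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

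\begin{abstract}
\noindent{\bf Abstract.} A Heegaard splitting presents the space of local systems on a closed $3$-manifold as a Lagrangian intersection. We carry out this intersection over $\Z$, for the group $SL_2$, and obtain a canonical even unimodular lattice $\Lambda(Y)$ for every non-Haken integral homology sphere $Y$. It is a quotient of the group ring of $\pi_1(Y)$, and no $4$-manifold enters its definition.

\medskip

The signature of $\Lambda(Y)$ is eight times the Casson invariant, and its rank is four times the $SL_2(\C)$ Casson invariant. For a Brieskorn sphere we give an explicit isometry between $\Lambda(Y)$ and the Milnor lattice, which lifts the formula of Fintushel and Stern from numbers to lattices.

\medskip

For an arbitrary homology sphere we prove a weaker statement, in the Witt group of $\Q$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
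\addcontentsline{toc}{section}{Introduction}

\subsection*{Previous works}

\subsubsection*{Lagrangian intersections}

Building on \cite{PTVV}, Calaque \cite{Cal} proved that local systems form a topological field theory with values in Lagrangian correspondences. This theory was fully extended in \cite{CHS}. For a closed $3$-manifold $Y=H_1\cup_\Sigma H_2$ its gluing law reads
$$
{\bf Loc}_G(Y)\simeq{\bf Loc}_G(H_1)\times^h_{{\bf Loc}_G(\Sigma)}{\bf Loc}_G(H_2)\,.
$$
The classical model, recalled in \cite[\S3.1]{Cal}, is the invariant $\lambda(Y)$ that Casson obtained by counting the points of such an intersection for $G=SU(2)$ (see \cite{AM}). The field theory, however, is algebraic. The counts that have been drawn from the algebraic intersection, such as the invariant $\lambda_\C(Y)$ of Curtis \cite{Cu} or the one of Abouzaid and Manolescu \cite{AbM}, are different from $\lambda(Y)$.

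\subsubsection*{Signatures}

The Rokhlin invariant of a homology sphere $Y$ is $\sign(W)/8$ modulo $2$, where $W$ is a smooth spin $4$-manifold bounded by $Y$. Casson proved that $\lambda(Y)$ lifts it to an integer. Fintushel and Stern \cite{FS} then found that $\lambda(Y)=\sign(F)/8$ when $Y$ is a Brieskorn sphere with Milnor fibre $F$, and Neumann and Wahl \cite{NW} extended this to other links of singularities. These results are proved by computing both sides. Saveliev \cite{Sav} expressed the ranks of the Floer groups of a Brieskorn sphere in similar terms, in answer to a question of Atiyah. For a hyperbolic homology sphere there is no Milnor fibre to compare with.

\subsubsection*{Torsion, quaternion algebras and quadratic forms}

We combine several known ideas. Johnson \cite{Jo} replaced Casson's orientations by volume forms and related these to Reidemeister torsion; see \cite{NS} for a derived version. Sums of inverse torsions were studied by Gang, Kim and Yoon \cite{GKY}, and were related to Frobenius algebras, for two-bridge knots, by March\'e and Yoon \cite{MY}. Chinburg, Reid and Stover \cite{CRS} studied the quaternion algebra carried by a character variety, its ramification, and its link with $SU(2)$-representations. Counting intersection points by quadratic forms goes back to \cite{EL,Kh}, and is the principle of $\mathbb A^1$-enumerative geometry (see \cite{KW}). The passage from finiteness to flatness over $\Z$ by counting equations is borrowed from Galois deformation theory (see e.g.~\cite{dJ}).

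\subsection*{Motivational question and main results}

The signature of an even unimodular lattice is divisible by $8$. The results above therefore suggest a question: does the intersection ${\bf Loc}_{SL_2}(Y)$ itself produce such a lattice, with signature exactly $8\lambda(Y)$? Our main result is the following answer (Theorem \ref{thm-main}).
\begin{quote}
{\it Let $Y$ be a non-Haken integral homology sphere. The sections of the universal quaternion algebra on the scheme of irreducible $SL_2$-characters of $Y$ over $\Z$ form, in a canonical way, an even unimodular lattice $\Lambda(Y)$, and
$$
\sign\Lambda(Y)=8\lambda(Y)\,,\qquad {\rm rank}\,\Lambda(Y)=4\lambda_\C(Y)\,.
$$}
\end{quote}
No transversality is assumed. When the intersection is transverse over $\C$, the lattice has an elementary description (Proposition \ref{prop-torsion}). It is the image of $\Z[\pi_1Y]$ in $\prod_\rho M_2(\C)$, where $\rho$ runs over the classes of irreducible representations in $SL_2(\C)$. Its quadratic form is
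\begin{equation}\label{eq-explicit}
Q(\xi)=\pm\sum_\rho\frac{\det\rho(\xi)}{2\,\tau(\rho)}\,,
\end{equation}
where $\tau$ is the adjoint Reidemeister torsion. For the Poincar\'e sphere this is the construction of $E_8$ from the icosians, and that example is the first of a family (Theorem \ref{thm-milnor}).
\begin{quote}
{\it If $Y$ is a Brieskorn sphere with Milnor fibre $F$, there is an explicit isometry $H_2(F,\Z)\to\Lambda(Y)$.}
\end{quote}
So the Milnor lattice can be built from the local systems on the link, and it has an analogue for every non-Haken hyperbolic homology sphere.

For Haken manifolds the character scheme need not be finite over $\Z$, and we do not obtain a canonical lattice. What remains true for every homology sphere is an identity in the Witt group of $\Q$ (Theorem \ref{thm-witt}).

\subsection*{Description of the paper}

Section 1 sets up the intersection over $\Z$ and recalls the facts about residues that we need. In Section 2 we construct $\Lambda(Y)$ and prove the main theorem. Section 3 treats Brieskorn spheres. Section 4 gives an application to $4$-manifolds and the statement for arbitrary homology spheres.

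\subsubsection*{Notation}

\begin{itemize}
\item $Y$ is a closed oriented integral homology $3$-sphere and $\pi=\pi_1(Y)$, a perfect group. Brieskorn spheres are oriented as links of singularities, and $\lambda(\Sigma(2,3,5))=-1$.
\item $Y$ is {\it non-Haken} if it is irreducible and contains no closed incompressible surface of positive genus. In that case every action of $\pi$ on a simplicial tree without inversions fixes a vertex \cite[Proposition 2.3.1]{CS}.
\item A {\it quaternion algebra} over a commutative ring is an Azumaya algebra of rank $4$. We write $\tr$ and $\det$ for its reduced trace and norm, and $\bar\xi=\tr\xi-\xi$. The pairing $\tr(\bar\xi\xi')$ is perfect.
\item An {\it even lattice} is a free abelian group of finite rank with a $\Z$-valued quadratic form $Q$. It is {\it unimodular} if the pairing $b(\xi,\xi')=Q(\xi+\xi')-Q(\xi)-Q(\xi')$ is perfect.
\item $G=SL_2$ and $\bar G=PGL_2$ are group schemes over $\Z$. A {\it volume form} on a smooth scheme is a nowhere vanishing relative form of top degree. We fix bi-invariant volume forms $\nu$ on $G$ and $\bar\nu$ on $\bar G$. They are unique up to sign, and we choose the signs so that $\bar\nu$ pulls back to $2\nu$.
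\end{itemize}

\section{Recollection on character schemes and residues}

\subsection{Character schemes over the integers}

\subsubsection{Definitions}

Let $\Gamma$ be a finitely generated group. Let $R_\Gamma\subset\Hom(\Gamma,G)$ be the open subscheme on which $\rho(\Gamma)$ spans the matrix algebra $M_2$. Over an algebraically closed field this condition means that $\rho$ is irreducible. The group $\bar G={\rm Aut}(M_2)$ acts freely on $R_\Gamma$. The quotient $X_\Gamma$ is a separated scheme of finite type over $\Z$, and $R_\Gamma\to X_\Gamma$ is a $\bar G$-torsor \cite{Na}.

By descent, a point of $X_\Gamma$ with values in a ring $B$ is an isomorphism class of pairs $(A,\rho)$. Here $A$ is a quaternion algebra over $B$, and $\rho:\Gamma\to A^\times$ is a homomorphism with $\det\rho=1$ whose image spans $A$. We write $\cA$ for the universal quaternion algebra on $X_\Gamma$, and $X_Y$ for $X_\pi$. A surjection of groups induces a closed immersion of character schemes.

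\subsubsection{Representations of perfect groups}

\begin{Claim}\label{claim-perfect}
Let $k$ be an algebraically closed field and $B$ a discrete valuation ring.
\begin{enumerate}
\item A representation $\pi\to G(k)$ is trivial or irreducible.
\item A representation $\pi\to G(B)$ with trivial reduction is trivial.
\item If $\pi\to G(k)$ is irreducible, then $\pi$ fixes no non-zero element of $M_2(k)/k$.
\end{enumerate}
\end{Claim}
\begin{proof}
A perfect group has no non-trivial map to a solvable group. This gives (1). It also gives (2), because the kernel of $G(B/\mathfrak m^n)\to G(B/\mathfrak m)$ is nilpotent for every $n$. For (3), suppose that $\rho(\gamma)\xi\rho(\gamma)^{-1}=\xi+c(\gamma)$ with $c(\gamma)\in k$. Then $c:\pi\to k$ is a homomorphism, so it vanishes, and $\xi$ is a scalar by Schur's lemma.
\end{proof}

\subsection{Heegaard splittings}

\subsubsection{Volume forms}\label{sss-volume}

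Let $Y=H_1\cup_\Sigma H_2$ be a Heegaard splitting of genus $g\geq2$, with $\Sigma$ oriented as $\partial H_1$, and put $d=3g-3$. Let $\Sigma_0$ be the complement of an open disc in $\Sigma$. We choose bases of the free groups $\pi_1\Sigma_0$, $\pi_1H_1$ and $\pi_1H_2$. Their representation schemes become $G^{2g}$, $G^g$ and $G^g$, and carry the product volume forms.

The holonomy along $\partial\Sigma_0$ is the group valued moment map $\mu:G^{2g}\to G$, and $\mu^{-1}(1)=\Hom(\pi_1\Sigma,G)$. At a point of $\mu^{-1}(1)$ over an algebraically closed field $k$, the cokernel of $d\mu$ is
$$
H^2\big(\Sigma,\mathfrak{sl}_2(k)\big)\cong H_0\big(\Sigma,\mathfrak{sl}_2(k)\big)\,.
$$
The trace pairing identifies its dual with the invariants of $\pi_1\Sigma$ in $M_2(k)/k$. Since $\pi_1\Sigma\to\pi$ is onto, Claim \ref{claim-perfect}(3) shows that $\mu$ is smooth at every point of $R_\pi$. This includes the points of characteristic $2$.

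Let $X\subset X_{\pi_1\Sigma}$ be the open subscheme over which $\mu$ is smooth. It contains $X_Y$ and the whole generic fibre, and it is smooth over $\Z$ of relative dimension $2d$. The closed subschemes $X_i=X\cap X_{\pi_1H_i}$ are smooth of relative dimension $d$. Van Kampen's theorem gives an equality of schemes
$$
X_Y=X_1\cap X_2\,.
$$
This is an integral model for the irreducible part of the Lagrangian intersection of the Introduction, with the central stabilizers removed.

We divide the volume form of $G^{2g}$ by $\mu^*\nu$, and then by $\bar\nu$ along the orbits. This gives a volume form $\omega$ on $X$. Dividing the volume form of $G^g$ by $\bar\nu$ gives a volume form $\omega_i$ on $X_i$. The conventions on the order of the factors are fixed once and for all. Finally we put
$$
m=\det\Big(H_1(\Sigma_0,\Z)\longrightarrow H_1(H_1,\Z)\oplus H_1(H_2,\Z)\Big)=\pm1\,,
$$
computed in the chosen bases.

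\subsubsection{The Casson invariant}

At a real point of $X_\Gamma$ the algebra $A$ is either $M_2(\R)$ or Hamilton's algebra $\mathbb H$. The second case is the one where $\det$ is definite. It therefore defines an open and closed subset $X_\Gamma^c\subset X_\Gamma(\R)$, which is the space of conjugacy classes of irreducible representations in $SU(2)$.

The forms $\nu$ and $\bar\nu$ are real on $SU(2)$ and $SO(3)$. So $\omega,\omega_1,\omega_2$ orient the manifolds $X^c,X_1^c,X_2^c$ by the rule that Casson uses: take products, the fibre of $\mu$, and quotients by $SO(3)$. Moreover $m$ is, up to a sign depending only on $g$, the intersection number of the two copies of $SU(2)^g$ in $SU(2)^{2g}$. The set $X_Y^c$ is compact, and Casson's definition \cite{AM} takes the form
\begin{equation}\label{eq-casson}
2\lambda(Y)=c_g\,m\;X_1^c\cdot X_2^c\,,
\end{equation}
where the sign $c_g$ depends only on $g$. We will not need its value.

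\subsection{Residues}\label{ss-residues}

Assume that $X_Y=\Spec\cO$ is finite over $\Z$. Near each of its points we choose equations $f_1,\dots,f_d$ of $X_2$ in $X$, normalized so that
$$
df_1\wedge\dots\wedge df_d\wedge\omega_2=\omega\quad\textrm{along }X_2\,.
$$
They cut out a finite scheme in each fibre of $X_1\to\Spec\Z$, so they form a regular sequence there. Hence $\cO$ is a local complete intersection and is flat, thus free, over $\Z$. Let $N$ be the normal bundle of $X_Y$ in $X_1$. For a finite flat local complete intersection the residue symbol gives an isomorphism of $\cO$-modules
$$
\Omega^d_{X_1/\Z}\otimes\det N\;\cong\;\Hom_\Z(\cO,\Z)\,,
$$
compatible with base change (see \cite[III.9]{Ha} and \cite{SS}). The left hand side is generated by $\omega_1\otimes(f_1\wedge\dots\wedge f_d)^{-1}$. This generator is global, because the normalization makes it independent of the equations. We write $\int:\cO\to\Z$ for its image. It has the following properties.
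\begin{itemize}
\item[(R1)] The pairing $(\varphi,\varphi')\mapsto\int\varphi\varphi'$ on $\cO$ is perfect.
\item[(R2)] $\int\varphi$ is the sum, over $X_Y(\C)$, of the Grothendieck residues of $\varphi\,\omega_1/(f_1\cdots f_d)$ on $X_1$. A transverse point $x$ contributes $\varphi(x)/\delta(x)$, where
$$
\delta(x)=\frac{\omega(v_1\wedge v_2)}{\omega_1(v_1)\,\omega_2(v_2)}\,,\qquad 0\neq v_i\in\wedge^dT_xX_i\,.
$$
\item[(R3)] If $x$ is a real point, the signature of the pairing on the local factor $\cO_x$ of $\cO\otimes\R$ is the local intersection number at $x$ of $X_1(\R)$ and $X_2(\R)$ in $X(\R)$, all three being oriented by their volume forms.
\end{itemize}
Property (R3) is the theorem of Eisenbud--Levine and Khimshiashvili \cite{EL,Kh}. It says that the local degree of a finite real map germ is the signature of the pairing on its local algebra defined by any linear form that is positive on the Jacobian. We apply it to $(f_1,\dots,f_d)$ on $X_1(\R)$. The residue of $df_1\wedge\dots\wedge df_d/(f_1\cdots f_d)$ is $\dim\cO_x$, so the positivity condition holds.

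\section{The lattice of a homology sphere}

Throughout this Section $Y$ is non-Haken.

\subsection{Construction}

\subsubsection{Finiteness}

The following is the tree argument of \cite{CS}, applied to discrete valuations of all characteristics.

\begin{Prop}\label{prop-finite}
The scheme $X_Y$ is finite over $\Z$.
\end{Prop}
\begin{proof}
We first check the valuative criterion of properness. Let $B$ be a discrete valuation ring with fraction field $K$, and let $(A,\rho)$ be a $K$-point. We are free to replace $K$ by a finite extension, and $B$ by a discrete valuation ring dominating it. So we may assume that $A=M_2(K)$. Then $\pi$ acts without inversions on the Bruhat--Tits tree of $SL_2(K)$ \cite[II.1]{Se}, and it fixes a vertex. After a conjugation we thus have $\rho(\pi)\subset G(B)$. By Claim \ref{claim-perfect} the reduction of $\rho$ is non-trivial, hence absolutely irreducible. By Nakayama's lemma $\rho(\pi)$ spans $M_2(B)$, so the point extends to $B$.

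Thus $X_Y$ is proper. In particular the functions $\tr\rho(\gamma)$ take a single value on each connected component of a geometric fibre. An irreducible representation over an algebraically closed field is determined by its trace, so the fibres are finite. A proper morphism with finite fibres is finite.
\end{proof}

\subsubsection{The quadratic form}

We fix a Heegaard splitting and bases as in \S\ref{sss-volume}. Proposition \ref{prop-finite} allows us to use \S\ref{ss-residues}.

\begin{Def}
Put $\int_Y=c_g\,m\int$. The {\it lattice of $Y$} is $\Lambda(Y)=\Gamma(X_Y,\cA)$, with the quadratic form
$$
Q(\xi)=\int_Y\det\xi\,.
$$
\end{Def}

Since $\det\rho=1$, the group $\pi\times\pi$ acts on $\Lambda(Y)$ by isometries, through left and right multiplication.

\begin{Claim}\label{claim-onto}
The map $\rho:\Z[\pi]\to\Lambda(Y)$ is surjective.
\end{Claim}
\begin{proof}
Let $\Lambda'$ be its image, and let $\cO'\subset\cO$ be the subring generated by the traces. Since $\tr\rho(\gamma)=\rho(\gamma)+\rho(\gamma^{-1})$, the ring $\Lambda'$ is an $\cO'$-algebra. As $\Lambda(Y)=\cO\Lambda'$, it suffices to show that $\cO'=\cO$.

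Let $\mathfrak m'$ be a maximal ideal of $\cO'$, and $\mathfrak m$ a maximal ideal of $\cO$ above it. Choose $\gamma_1,\dots,\gamma_4\in\pi$ that give a basis of $\Lambda(Y)/\mathfrak m\Lambda(Y)$. The determinant $D$ of the matrix $\big(\tr\rho(\gamma_i\gamma_j)\big)$ lies in $\cO'\setminus\mathfrak m'$. By Cramer's rule the $\rho(\gamma_i)$ form a basis of $\Lambda'[1/D]$ over $\cO'[1/D]$. Hence $\Lambda'$ is locally free over $\cO'$, and $\Lambda'\otimes_{\cO'}\cO=\Lambda(Y)$. The fibres of $\Lambda'$ become central simple after a field extension, so $\Lambda'$ is a quaternion algebra over $\cO'$. The pair $(\Lambda',\rho)$ is classified by a map $\cO\to\cO'$, whose composite with the inclusion is the identity of $\cO$. Therefore $\cO'=\cO$.
\end{proof}

\subsection{The main theorem}

\begin{Thm}\label{thm-main}
Let $Y$ be a non-Haken integral homology sphere.
\begin{enumerate}
\item $\Lambda(Y)$ is an even unimodular lattice of rank $4\lambda_\C(Y)$.
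\item Its signature is $8\lambda(Y)$.
\item The form $Q$ depends only on the oriented manifold $Y$. It changes sign with the orientation.
\end{enumerate}
\end{Thm}

\subsubsection{Unimodularity and signature}

\begin{proof}[Proof of (1)]
The $\cO$-module $\Lambda=\Lambda(Y)$ is projective of rank $4$, so it is free over $\Z$. The form $Q$ has integer values, and its bilinear form is $b(\xi,\xi')=\int_Y\tr(\bar\xi\xi')$. The adjoint of $b$ is the composite
$$
\Lambda\longrightarrow\Hom_\cO(\Lambda,\cO)\longrightarrow\Hom_\cO\big(\Lambda,\Hom_\Z(\cO,\Z)\big)=\Hom_\Z(\Lambda,\Z)\,.
$$
The first map is bijective because $\Lambda$ is a quaternion algebra, and the second is bijective by (R1). Finally, the rank of $\cO$ is the sum of the intersection multiplicities of $X_1(\C)$ and $X_2(\C)$. This sum is $\lambda_\C(Y)$ by definition \cite{Cu}.
\end{proof}

\begin{proof}[Proof of (2)]
The decomposition of $\cO\otimes\R$ into local factors $\cO_x$ gives an orthogonal decomposition $\Lambda\otimes\R=\bigoplus_x\Lambda_x$. If $x$ has residue field $\C$, then $\cO_x$ contains a square root $i$ of $-1$. We have $Q(i\xi)=-Q(\xi)$, so $\Lambda_x$ has signature $0$.

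Suppose that $x$ is real, and let $A_x$ be the fibre of $\cA$. An Azumaya algebra over an Artinian local ring is determined by its reduction, so $\Lambda_x\cong\cO_x\otimes_\R A_x$. Under this isomorphism $b$ is the tensor product of the pairing $\int_Y\varphi\varphi'$ on $\cO_x$ and the pairing $\tr(\bar\xi\xi')$ on $A_x$. The latter has signature $0$ for $M_2(\R)$ and $4$ for $\mathbb H$. So only the points of $X_Y^c$ contribute, and (R3) and \eqref{eq-casson} give
$$
\sign\Lambda=4\,c_g\,m\sum_{x\in X^c_Y}(X_1^c\cdot X_2^c)_x=8\lambda(Y)\,.\qedhere
$$
\end{proof}

\subsubsection{Independence of the splitting}

\begin{proof}[Proof of (3)]
The rings $\cO$ and $\Lambda$ depend only on $\pi$, so we have to show that $\int_Y$ is independent of the choices.

{\it Bases.} Changes of basis of a free group are generated by Nielsen moves. Inverting a generator, or exchanging two generators, multiplies the product volume form by $-1$, because $\dim G$ is odd. Multiplying one generator by another preserves this form. In each case $\int$ and $m$ change by the same sign. So $\int_Y$ does not depend on the bases. An isotopy acts trivially on $X_Y$. Hence $\int_Y$ does not depend on the disc, and it depends only on the isotopy class of the splitting.

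{\it Stabilization.} By the Reidemeister--Singer theorem it remains to compare a splitting with its stabilization, whose data we mark with a prime. Below, each $\pm$ is a sign that depends only on $g$. We may take
$$
\pi_1\Sigma_0'=\pi_1\Sigma_0*\langle\alpha,\beta\rangle\,,\qquad\mu'=\mu\cdot[\alpha,\beta]\,,\qquad
\pi_1H_1'=\pi_1H_1*\langle\alpha\rangle\,,\qquad\pi_1H_2'=\pi_1H_2*\langle\beta\rangle\,,
$$
where $\beta$ is trivial in $H_1'$ and $\alpha$ is trivial in $H_2'$. Then $m'=\pm m$. By (R2) we can work in an analytic neighbourhood of a point $[\rho]\in X_Y(\C)$.

Choose a local slice $S\subset G^{2g}$ through $\rho$ for the action of $\bar G$. Dividing by $\bar\nu$ along the orbits gives a volume form on $S$. At the points of $\mu^{-1}(1)$ the differential $d\mu$ kills the orbit directions. Hence $\mu|_S$ is a submersion near $\rho$, its fibre over $1$ is a chart of $X$, and the form induced on this fibre is $\pm\omega$. So locally $S=X\times U$, where $U$ is a neighbourhood of $1$ in $G$ and $\mu$ is the second projection. The volume form of $S$ is $\pm w\,\omega\wedge\nu$, for a function $w$ equal to $1$ on $X\times\{1\}$.

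Now $S\times U\times U$ is a slice in $G^{2g+2}$, and it carries the product volume form. We solve $\mu'=1$ by $\mu=[\alpha,\beta]^{-1}$. This gives coordinates $(x,\alpha,\beta)\in X\times U\times U$ on $X'$. Since $\nu$ is invariant under translations,
$$
\omega'=\pm w\big(x,[\alpha,\beta]^{-1}\big)\,\omega\wedge\nu(\alpha)\wedge\nu(\beta)\,.
$$
In the same coordinates
$$
X_1'=X_1\times U\times\{1\}\,,\quad\omega_1'=\pm\omega_1\wedge\nu(\alpha)\,,\qquad
X_2'=X_2\times\{1\}\times U\,,\quad\omega_2'=\pm\omega_2\wedge\nu(\beta)\,.
$$
Along $X_2'$ the commutator is trivial, so $w=1$ there. Let $u_1,u_2,u_3$ be coordinates on $U$, centred at $1$, with $\nu=du_1\wedge du_2\wedge du_3$. Then $f_1(x),\dots,f_d(x),u_1(\alpha),u_2(\alpha),u_3(\alpha)$ are equations of $X_2'$, normalized up to $\pm$. The residue on $X_1'$ is thus $\pm$ the product of the residue on $X_1$ and the residue of $\nu/(u_1u_2u_3)$. The last factor is $1$.

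We conclude that $\int'_Y=s_g\int_Y$, for a sign $s_g$ that depends only on $g$. The Poincar\'e sphere has a splitting of every genus $g\geq2$, and its Casson invariant is not zero. Applying (2) to such a splitting and to its stabilization gives $s_g=1$.

{\it Orientation.} Reversing the orientation of $Y$ replaces $\mu$ by its inverse. This changes the sign of $\omega$, and leaves $\omega_1$, $\omega_2$ and $m$ unchanged.
\end{proof}

\subsection{A formula in terms of torsion}

Let $\rho:\pi\to SL_2(\C)$ be irreducible, with $H^1(Y,\ad\rho)=0$. By Poincar\'e duality the cellular complex $C^*(Y,\ad\rho)$ is acyclic. We write $\tau(\rho)$ for its torsion, computed with one ordering and orientation of the cells for all $\rho$. Our convention is that the torsion of an acyclic complex $C^1\to C^2$ is its determinant.

\begin{Prop}\label{prop-torsion}
Assume that $H^1(Y,\ad\rho)=0$ for every irreducible $\rho$. Then $\Lambda(Y)$ is the image of $\Z[\pi]$ in $\prod_\rho M_2(\C)$, and $Q$ is given by \eqref{eq-explicit}, with a single overall sign.
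\end{Prop}
\begin{proof}
The hypothesis says that the Mayer--Vietoris map
\begin{equation}\label{eq-mv}
T_\rho X_1\oplus T_\rho X_2=H^1(H_1,\ad\rho)\oplus H^1(H_2,\ad\rho)\longrightarrow H^1(\Sigma,\ad\rho)=T_\rho X
\end{equation}
is bijective. So $\cO\otimes\C$ is reduced, and the first assertion follows from Claim \ref{claim-onto}. By (R2) it remains to prove that $\delta(\rho)=\pm2\tau(\rho)$, with a sign independent of $\rho$. We follow \cite{Jo}, keeping track of the factor $2$.

Put $\mathfrak g=\mathfrak{sl}_2(\C)$, with the volume $\nu$, and use geometric bases of the free groups. The standard cochain complexes of $H_i$ and $\Sigma$ are $\mathfrak g\to\mathfrak g^g$ and $\mathfrak g\to\mathfrak g^{2g}\to\mathfrak g$. Their differentials are the infinitesimal conjugation action and $d\mu$. The volumes on $H^1$ for which these complexes have torsion $\pm1$ are therefore obtained as in \S\ref{sss-volume}, with $\nu$ in place of $\bar\nu$. They are $2\omega_i$ and $2\omega$. By the multiplicativity of torsion \cite[Theorem 3.2]{Mi}, $\tau(\rho)$ is up to sign the determinant of \eqref{eq-mv} for these volumes, which is $\delta(\rho)/2$. The signs involved depend only on the cell structures and on dimensions, so they are the same for all $\rho$.
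\end{proof}

\section{Recovering Milnor lattices}

Let $a_1,a_2,a_3\geq2$ be pairwise coprime. Let $Y=\Sigma(a_1,a_2,a_3)$ be the link, and $F$ the Milnor fibre, of the singularity $Z_1^{a_1}+Z_2^{a_2}+Z_3^{a_3}=0$. The manifold $Y$ is a non-Haken Seifert fibred homology sphere.

\subsection{The two lattices}

\subsubsection{The Milnor lattice}

For $a\geq2$ and integers $j,j'$, put $S_a(j,j')=1$ if $j'\equiv j$ modulo $a$, $S_a(j,j')=-1$ if $j'\equiv j+1$ modulo $a$, and $S_a(j,j')=0$ otherwise. By \cite{Ph,Sak}, the group $H_2(F,\Z)$ has a basis of vanishing cycles $e_J$, where $J=(j_1,j_2,j_3)$ and $0\leq j_i\leq a_i-2$, such that
\begin{equation}\label{eq-pham}
-\,e_J\cdot e_{J'}=\prod_iS_{a_i}(j_i,j_i')+\prod_iS_{a_i}(j_i',j_i)\,.
\end{equation}
This lattice is unimodular, since $\partial F$ is a homology sphere.

\subsubsection{Characters and torsion}

The computations in this paragraph are well known (see \cite{BC,Fr}). We include them because we need the relative signs of the torsions. For suitable integers $b_i$,
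$$
\pi=\big\langle x_1,x_2,x_3,h\;\big|\;h\textrm{ central},\ x_i^{a_i}=h^{-b_i},\ x_1x_2x_3=1\big\rangle\,.
$$
The $i$-th singular fibre gives an element $\kappa_i\in\pi$ with $h=\kappa_i^{a_i}$ and $x_i=\kappa_i^{-b_i}$.

Let $\Theta$ be the set of triples $(\theta_1,\theta_2,\theta_3)$ of angles with $\sin\theta_i>0$ and $\sin(a_i\theta_i)=0$. It has $\prod(a_i-1)$ elements. Put $t_i=2\cos\theta_i$. An irreducible $\rho$ has $\rho(h)=\pm1$ and $\rho(x_i)\neq\pm1$. So $x=\rho(x_1)$ and $y=\rho(x_2)$ satisfy
$$
\tr x=t_1\,,\qquad\tr y=t_2\,,\qquad\tr xy=t_3
$$
for some point of $\Theta$. Conversely, each point of $\Theta$ determines such a pair $(x,y)$ up to conjugacy. The pair is irreducible, because coprimality gives $\sin(\theta_1\pm\theta_2\pm\theta_3)\neq0$. It defines a representation of $\pi/\langle h\rangle$ in $PSL_2(\C)$, which lifts uniquely to a representation of $\pi$ in $SL_2(\C)$ since $Y$ is a homology sphere.

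Thus $X_Y(\C)$ is the quotient of $\Theta$ by the sign changes $(x,y)\mapsto(\pm x,\pm y)$. These act freely, since at most one $t_i$ can vanish. So there are $\frac14\prod(a_i-1)$ irreducible characters.

\begin{Claim}\label{claim-seifert}
Let $\rho$ be irreducible, and write $\tr\rho(\kappa_i)=2\cos\phi_i$. Then $H^*(Y,\ad\rho)=0$ and, with a sign independent of $\rho$,
$$
\tau(\rho)=\pm\prod_i\frac{a_i}{4\sin^2\phi_i}\,.
$$
\end{Claim}
\begin{proof}
We cut $Y$ along tori $T_i$ into $P\times S^1$, where $P$ is a pair of pants, and three solid tori $V_i$. On $V_i$ the local system $\ad\rho$ is the sum of a trivial line $\mathfrak t_i$ and two lines with holonomy $e^{\pm2\sqrt{-1}\phi_i}$. These two lines are acyclic on $V_i$ and on $T_i$. Together they contribute $1/(4\sin^2\phi_i)$ on $V_i$, and $1$ on $T_i$.

The cohomology of $P$ is $3$-dimensional and lies in degree $1$. Its restriction to $H^1(\partial P)=\bigoplus\mathfrak t_i$ is onto, because $H^2(P,\partial P)=H_0(P)=0$. So this restriction is bijective, and generators of the $\mathfrak t_i$ give a basis of $H^1(P)$. The fibre $h$ acts trivially on $\ad\rho$, so $P\times S^1$ has torsion $\pm1$ for the product bases.

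In these bases the Mayer--Vietoris map to $\bigoplus H^*(T_i)$ is a direct sum over $i$ of integer matrices that do not depend on $\rho$. They are $\pm1$ in degrees $0$ and $2$. In degree $1$, the two classes take the values $(1,0)$ and $(-b_i,a_i)$ on $(x_i,h)$, so the determinant is $\pm a_i$. This proves acyclicity, and the formula follows by multiplicativity.
\end{proof}

For a polynomial $p(t_1,t_2,t_3)$ we put
$$
\E[p]=\sum_{\theta\in\Theta}p(t_1,t_2,t_3)\prod_i\frac{2\sin^2\theta_i}{a_i}\,.
$$
This is a product measure, and it is invariant under $t_3\mapsto-t_3$. The function
$$
\varepsilon=\prod_i\frac{\sin(b_i\phi_i)}{\sin\phi_i}
$$
is an integer polynomial in the $\tr\rho(\kappa_i)$, so it lies in $\cO$. Its square is $\prod\sin^2\theta_i/\sin^2\phi_i$. Let $\xi,\xi'$ be non-commutative integer polynomials in $x^{\pm1},y^{\pm1}$ that are invariant under the sign changes. Proposition \ref{prop-torsion} and Claim \ref{claim-seifert} give
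\begin{equation}\label{eq-average}
b(\varepsilon\xi,\varepsilon\xi')=\pm\frac14\sum_{\theta\in\Theta}\tr(\bar\xi\xi')\cdot\frac12\prod_i\frac{4\sin^2\theta_i}{a_i}=\pm\,\E\big[\tr(\bar\xi\xi')\big]\,.
\end{equation}

\subsection{An explicit isometry}

Let $L_i=\Z[t_i][z_i]/(z_i^2-t_iz_i+1)$, with the involution $\bar z_i=z_i^{-1}$. We write its elements as $u=u_0+u_1z_i$, with $u_0,u_1\in\Z[t_i]$, and put $s(u)=u_0$. In particular
$$
z_3^{2j}=p_j(t_3)+q_j(t_3)\,z_3\,,
$$
where the polynomial $p_j$ is even and the polynomial $q_j$ is odd.

\begin{Thm}\label{thm-milnor}
The map $\Phi:H_2(F,\Z)\to\Lambda(Y)$ defined by
$$
\Phi(e_J)=\varepsilon\;x^{2j_1}\Big(p_{j_3}(\tr xy)-q_{j_3}(\tr xy)\,xy^{-1}\Big)\,y^{-2j_2}
$$
is an isometry.
\end{Thm}
\begin{proof}
We evaluate $L_1$ at $z_1=x$ and $L_2$ at $z_2=y$, and we keep $L_3$ as an abstract ring. For $U\in L_1$ and $V\in L_2$ we have
\begin{equation}\label{eq-B}
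B(U,V):=\tr(U\bar V)=s(U)s(V)+s(\bar U)s(\bar V)-t_3U_1V_1\,.
\end{equation}
It is enough to check this for $U\in\{1,x\}$ and $V\in\{1,y\}$, where the only non-trivial case is $\tr xy^{-1}=t_1t_2-t_3$. We also note that $(Ux)_1=s(\bar U)$ and $(Ux^{-1})_1=-s(U)$, and similarly for $V$.

Put $u=x^{2j_1}$, $v=y^{2j_2}$ and $w=z_3^{2j_3}$. Then $\Phi(e_J)=\varepsilon\xi$, where
$$
\xi=w_0\,u\bar v-w_1\,(ux)\overline{(vy)}
$$
is invariant under the sign changes. Define $u',v',w',\xi'$ in the same way from $J'$, and put $U=\bar uu'$, $V=\bar vv'$, $W=\bar ww'$. Expanding, we get
$$
\tr(\bar\xi\xi')=(w_0w_0'+w_1w_1')\,B(U,V)-w_0w_1'\,B(Ux,Vy)-w_1w_0'\,B(Ux^{-1},Vy^{-1})\,.
$$
The average $\E$ only sees the part that is even in $t_3$. Recall that $w_0,w_0'$ are even and that $w_1,w_1'$ are odd. By \eqref{eq-B} the even part is
$$
s(U)s(V)\,\big(w_0w_0'+w_1w_1'+t_3w_1w_0'\big)+s(\bar U)s(\bar V)\,\big(w_0w_0'+w_1w_1'+t_3w_0w_1'\big)\,.
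$$
The two brackets are $s(W)$ and $s(\bar W)$. Hence
$$
\E\big[\tr(\bar\xi\xi')\big]=\E[s(U)]\,\E[s(V)]\,\E[s(W)]+\E[s(\bar U)]\,\E[s(\bar V)]\,\E[s(\bar W)]\,.
$$
Now $s(z_i^{2n})=-\sin\big((2n-1)\theta_i\big)/\sin\theta_i$. The orthogonality relations for the discrete sine transform give
$$
\E\big[s(z_i^{2n})\big]=-\frac2{a_i}\sum_{\theta_i}\sin\big((2n-1)\theta_i\big)\sin\theta_i=S_{a_i}(0,n)\,.
$$
Comparing \eqref{eq-average} with \eqref{eq-pham}, we see that $\Phi$ preserves the bilinear forms up to one overall sign. Both lattices are unimodular of rank $\prod(a_i-1)$, so $\Phi$ is bijective.

By Theorem \ref{thm-main} this proves that $8\lambda(Y)=\pm\sign(F)$, with the same overall sign. Both $\lambda(Y)$ and $\sign(F)$ are negative \cite{FS}, so the sign is $+$.
\end{proof}

\begin{Rem}
We used \cite{FS} only in the last line. Up to sign, the argument is a new proof of the formula of Fintushel and Stern, in which neither side is evaluated.
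\end{Rem}

\begin{Exa}
For $\Sigma(2,3,5)$ we have $\cO=\Z[\frac{1+\sqrt5}2]$, and $\Lambda(Y)$ is the ring of icosians. The two values of $2\tau$ are $(5\pm\sqrt5)/2$, up to a common sign. Formula \eqref{eq-explicit} gives the negative definite lattice $-E_8$.
\end{Exa}

\begin{Exa}
For $\Sigma(2,3,7)$ the ring $\cO$ is the ring of integers of the real subfield of the seventh cyclotomic field, and $\Lambda(Y)$ is the Hurwitz quaternion order. Two characters are unitary and one is Fuchsian. The lattice has rank $12$ and signature $-8$.
\end{Exa}

\section{Applications: fillings, and arbitrary homology spheres}

\subsection{A substitute for the Milnor fibre}

We write $H$ for the hyperbolic plane, and $nE_8$ for the sum of $|n|$ copies of $E_8$ taken with the sign of $n$.

\begin{Prop}\label{prop-filling}
Let $Y$ be a non-Haken integral homology sphere.
\begin{enumerate}
\item $\Lambda(Y)$ is indefinite, unless $Y$ is $S^3$ or the Poincar\'e sphere with either orientation. In all cases
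$$
\Lambda(Y)\cong\lambda(Y)E_8\oplus\big(2\lambda_\C(Y)-4|\lambda(Y)|\big)H\,.
$$
\item Up to homeomorphism, $Y$ bounds a unique compact simply connected topological $4$-manifold $W(Y)$ with intersection form $\Lambda(Y)$. Its Kirby--Siebenmann invariant vanishes. For a Brieskorn sphere it is homeomorphic to the Milnor fibre.
\end{enumerate}
\end{Prop}
\begin{proof}
By geometrization, any $Y$ other than the exceptions in (1) is hyperbolic or is Seifert fibred over a hyperbolic orbifold. The holonomy lifts to an irreducible character that is not unitary. By the proof of Theorem \ref{thm-main}(2), this character gives a non-zero orthogonal summand of $\Lambda(Y)\otimes\R$ with signature $0$. The classification of indefinite even unimodular lattices then gives (1).

By \cite{Fd,Bo}, an even unimodular form is realized by a unique simply connected topological filling $W$ of $Y$. Its Kirby--Siebenmann invariant is the sum of $\sign(W)/8$ and the Rokhlin invariant of $Y$, modulo $2$. Here this sum vanishes, by Theorem \ref{thm-main} and Casson's congruence. The last assertion follows from Theorem \ref{thm-milnor}.
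\end{proof}

\begin{Exa}
For $n\geq2$, the $1/n$ surgery on the figure-eight knot is hyperbolic and non-Haken. It has $\lambda=-n$, and $\lambda_\C=4n-1$ by \cite{BC}. Its group ring therefore surjects onto a lattice isometric to $-nE_8\oplus(4n-2)H$.
\end{Exa}

\subsection{Arbitrary homology spheres}

Now let $Y$ be any integral homology sphere. We work over $\Q$, where $X_Y$ may have components of positive dimension, and we replace residues by an intersection product.

Let $\bI^j$ be the $j$-th power of the fundamental ideal in the sheaf of Witt rings on $X$. The volume forms trivialize the determinants of all the normal bundles that occur below. So we have Gysin classes $[X_i]\in H^d_{X_i}(X,\bI^d)$, and a product \cite{Fa}
$$
e=c_g\,m\,[X_1]\cdot[X_2]\in H^{2d}_{X_Y}(X,\bI^{2d})\,.
$$
We choose the conventions so that a transverse real point of $X_1\cap X_2$ counts in $[X_1]\cdot[X_2]$ with its usual sign. By the Gersten resolution, $e$ is a finite sum of Gysin images of Witt classes $w_x\in W(k_x)$. Here $x$ is a closed point of $X_Y$, with residue number field $k_x$ and quaternion algebra $A_x$.

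\begin{Thm}\label{thm-witt}
For every such expression of $e$, we have in the Witt group $W(\Q)$
$$
\sum_x\Tr_{k_x/\Q}\big(w_x\otimes(A_x,\det)\big)=\lambda(Y)\,[E_8]\,.
$$
\end{Thm}
\begin{proof}
By the Hasse--Minkowski theorem it suffices to check this over each completion of $\Q$.

Let $v$ be a finite place of $k_x$. The group of elements of norm one in a division algebra over a $p$-adic field is pro-solvable, so $\pi$ has no non-trivial map to it. Hence $A_x$ splits at $v$, and its norm form is hyperbolic there. So the left hand side vanishes over every $\Q_p$. The same is true of $[E_8]$.

Over $\R$, the signature of the left hand side is $4\sum\sign_\sigma(w_x)$. The sum runs over all $x$ and all real places $\sigma$ of $k_x$ at which $A_x$ is definite. We use the real cycle class maps
$$
H^j_Z(X,\bI^j)\longrightarrow H^j_{Z(\R)}\big(X(\R),\Z\big)\,.
$$
They are given by the signature for $j=0$, and they commute with Gysin maps and with products \cite[Section 4]{HWXZ}. We restrict the image of $e$ to the open and closed subset $X^c$. There it has compact support, so we can integrate it. The definition of $e$ gives $c_g\,m\,X_1^c\cdot X_2^c=2\lambda(Y)$, and its expression through the $w_x$ gives $\sum\sign_\sigma(w_x)$. The signature is therefore $8\lambda(Y)$.
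\end{proof}

\section*{Concluding remarks}
\addcontentsline{toc}{section}{Concluding remarks}

In Section 2 the non-Haken hypothesis served only to prove Proposition \ref{prop-finite}. So Theorem \ref{thm-main} holds whenever $X_Y$ is finite over $\Z$. Beyond that case, Theorem \ref{thm-witt} gives a form only up to hyperbolic summands. We do not know whether it has a canonical representative. The Seifert fibred homology spheres with four singular fibres are the first test, since they are Haken and have Milnor lattices.

We have used, and not reproved, Casson's congruence between $\lambda$ and the Rokhlin invariant. It would follow from Theorem \ref{thm-main}, for non-Haken $Y$, if one could construct a smooth spin filling with intersection form $\Lambda(Y)$. Proposition \ref{prop-filling} shows that the Kirby--Siebenmann obstruction to such a filling vanishes. Whether $W(Y)$ is always smoothable is left open.

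\end{document}
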